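\documentclass[12pt]{amsart}

\usepackage[margin=2.9cm]{geometry}
\usepackage{amssymb,amsmath,enumerate,bm}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathbb B}
\newcommand{\A}{\mathcal A}
\newcommand{\Y}{\mathcal Y}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\aaa}{(\mathfrak a)}
\newcommand{\bbb}{(\mathfrak b)}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theo]{Remark}
\newtheorem{example}[theo]{Example}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
We prove that every CR homeomorphism between smooth, minimal, strongly Levi nondegenerate submanifolds of $\C^N$ is a smooth diffeomorphism. The codimension and the signature of the Levi form are arbitrary, and nothing is assumed on the modulus of continuity of the map or on its inverse. As a consequence, the jet determination theorems for such submanifolds hold for maps which are merely continuous.
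\end{abstract}

\title[Lifts of CR homeomorphisms and the regularity problem]{Lifts of CR homeomorphisms and the regularity problem in arbitrary signature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section*{Introduction}

A jet determination theorem compares the derivatives of two CR maps at a point, and so presupposes that these derivatives exist. In higher codimension, the theorems obtained with stationary discs \cite{bbm,tu20,bm} are stated for maps of class $\mathcal C^2$ or $\mathcal C^3$, although the tangential Cauchy--Riemann equations make sense for continuous maps. Whether a CR homeomorphism is automatically smooth is the local form of the question settled by Fefferman's mapping theorem \cite{fe}. For Levi nondegenerate hypersurfaces the answer is yes. The definite case is due to Pinchuk and Tsyganov \cite{pt}, and in the indefinite case all CR functions extend holomorphically to a neighborhood.

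In higher codimension, CR diffeomorphisms of class $\mathcal C^1$ between minimal Levi nondegenerate submanifolds are smooth \cite{tu94,la}. Below $\mathcal C^1$, the general results that we know of require a positivity condition. Forstneri\v c treated strongly pseudoconvex quadrics \cite{fo2}, and strongly pseudoconvex submanifolds under an additional extension hypothesis \cite{fo1}. Using a higher codimensional version of Lempert's extremal discs \cite{le}, Tumanov proved that a homeomorphism $F$ between strongly pseudoconvex Levi generating submanifolds is smooth if $F$ and $F^{-1}$ are both CR and both H\"older continuous \cite{tu01,tu04}, \cite[Theorem 1.2]{tu20}. Lahond\`es \cite{lah} studied homeomorphisms of rigid polynomial submanifolds which are holomorphic near one point. At the opposite extreme from strong pseudoconvexity, if no nonzero combination of the Levi forms is semidefinite, then CR functions extend holomorphically \cite{bp}.

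Unlike for hypersurfaces, these two situations do not exhaust the nondegenerate case. The Levi forms may have semidefinite combinations and no definite one. Then CR functions can be very singular, and the methods based on strong pseudoconvexity do not apply. This happens for Meylan's counterexample to $2$-jet determination \cite{gm}, and it happens somewhere on every connected submanifold which has points of both of the previous kinds. The theory of stationary discs in \cite{bbm,bm} is set in the class of strongly Levi nondegenerate submanifolds, where no sign condition is imposed. We solve the regularity problem in this class.

\begin{theo}\label{theomain}
Let $M,M'\subset\C^N$ be $\mathcal C^\infty$ generic submanifolds, let $F:M\to M'$ be a homeomorphism whose components are CR functions, and let $p\in M$. Assume that $M$ and $M'$ are minimal and strongly Levi nondegenerate at $p$ and $F(p)$ respectively. Then $F$ is a $\mathcal C^\infty$ diffeomorphism near $p$. If $M$ and $M'$ are real-analytic, then $F$ extends biholomorphically to a neighborhood of $p$.
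\end{theo}

The main point is that pseudoconvexity is not needed. To our knowledge, the indefinite case is new even for H\"older maps between quadrics. The other hypotheses of Tumanov's theorem disappear as well. In particular, we show that the inverse of a CR homeomorphism is always CR (Theorem \ref{theoinv}; for hypersurfaces see Diederich and Pinchuk \cite{dp}). Neither minimality nor nondegeneracy can be omitted (Example \ref{exnec}). As an application, the $2$-jet determination theorem of Bertrand and Meylan \cite{bm} holds, on smooth Levi generating submanifolds, for CR homeomorphisms (Corollary \ref{corjet}).

Let us describe the main idea. The map $F$ extends biholomorphically to a wedge, over which it lifts to the cotangent bundle. Once this lift is known to respect the conormal bundles at the edge, one can apply a reflection argument going back to Webster \cite{we} and Pinchuk--Khasanov \cite{pk}. So move $F(Z)$ by $\eps$ along $M'$, and call $Z_1$ the preimage of the new point. If $\xi$ is conormal to $M$ at $Z$, we would like $\re\xi\cdot(Z_1-Z)$ to be $o(\eps)$. This quantity is essentially the Levi form of $Z_1-Z$. Continuity gives no such bound on its size, and in the indefinite case it has no sign. We create a sign by letting both points move: $Z$ leaves the base point only in the negative directions of the Levi form, and $Z_1$ only in the positive ones. Such pairs may form a very wild set, but for topological reasons they contribute to certain exponential integrals. The growth rate of these integrals is plurisubharmonic on the cotangent bundle, and it carries the sign from the conormal bundle into the wedge, where $F$ can be differentiated. The integrals are modeled on the Baouendi--Treves formula \cite{bt} and on the contour integrals of Sj\"ostrand \cite{sj}. The use of topologically nontrivial cycles to obtain maximum principles is classical in the theory of polynomial hulls \cite{br}.

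\vspace{0.5cm}

The paper is organized as follows. The first section collects the definitions and the tools from one and several complex variables. In the second section we treat the inverse map, construct the plurisubharmonic function (Proposition \ref{proppsh}, the key step), and deduce the boundary behavior of the lift. The main theorem is proved in 2.5 in a slightly stronger form, and applied to jet determination in 2.6.

\section{Preliminaries}

For $a,b\in\C^k$ we write $a\cdot b=\sum a_jb_j$ and $[a]^2=a\cdot a$. The open ball with center $a$ and radius $s$ is $\B(a,s)$. We write $\Delta$ for the unit disc, $\zeta=t+iy$, $\Delta_r^+=\{|\zeta|<r,\ y>0\}$ and $\Delta^+=\Delta_1^+$. Smooth means $\mathcal C^\infty$, and the constant $C$ may change from line to line.

\subsection{Nondegenerate generic submanifolds}
Let $M\subset\C^N$ be a smooth generic submanifold of codimension $d\geq1$, with $N=n+d$. In suitable holomorphic coordinates $Z=(z,w)\in\C^n\times\C^d$ centered at a given point of $M$, we have $M=\{\rho=0\}$ with
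\begin{equation}\label{eqred}
\rho=\im w-\varphi(z,\re w),\qquad \varphi_j(z,u)={}^t\bar zA_jz+O(|z|^3+|u|^3),
\end{equation}
where $A_1,\ldots,A_d$ are Hermitian matrices. We parametrize $M$ by
$$X(a)=(z,u+i\varphi(z,u)),\qquad a=(z,u)\in\C^n\times\R^d=\R^{2n+d}.$$
Let $\Xi=2\partial\rho=(\Xi_z,\Xi_w)$. This is a $d\times N$ matrix with $\re(\Xi V)=d\rho(V)$ and $i\Xi_w(0)=I$. The conormal bundle is $N^*M=\{(x,c\,\Xi(x))\ |\ x\in M,\ c\in\R^d\}\subset\C^{2N}$. Its fiber at $x$ consists of the covectors whose real part vanishes on $T_xM$.

\begin{defi}
The submanifold $M$ is {\it strongly Levi nondegenerate} (resp. {\it strongly pseudoconvex}) at $0$ if $\sum c_jA_j$ is invertible (resp. positive definite) for some $c\in\R^d$. It is {\it minimal} at $0$ if no germ at $0$ of a proper submanifold of $M$ has the same complex tangent spaces as $M$. We also consider the conditions
\begin{center}
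$\aaa$ \ $A_1,\ldots,A_d$ are linearly independent, \qquad $\bbb$ \ $\bigcap_j\ker A_j=\{0\}$.
\end{center}
\end{defi}

Condition $\aaa$, which says that $M$ is Levi generating, implies finite type and hence minimality. Strong Levi nondegeneracy implies $\bbb$.

\begin{lemma}\label{lemtr}
\begin{enumerate}[i.]
\item If $\sum c_jA_j$ is invertible, then near $(0,c\,\Xi(0))$ the manifold $N^*M$ is totally real of real dimension $2N$.
\item If $\bbb$ holds and $S=\Xi_w^{-1}\Xi_z$, then $\{(x,S(x))\ |\ x\in M\}$ is totally real near $(0,0)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The first point is \cite[Proposition 1.1]{tu01}, and the second is Webster's observation \cite{we}. Indeed, a complex line tangent to the graph at the origin projects onto a line $\C(z,0)\subset T^c_0M$ on which $dS(0)$ is complex linear. But the rows of $dS(0)(z,0)$ are a fixed nonzero multiple of the rows ${}^t\bar zA_j$, which are antilinear in $z$. Thus $z\in\bigcap\ker A_j$.
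\end{proof}

\begin{example}
The quadric $\im w_1=|z_1|^2$, $\im w_2=2\re(z_1\bar z_2)$ in $\C^4$ is strongly Levi nondegenerate and satisfies $\aaa$. It is not strongly pseudoconvex, and it carries continuous CR functions such as $\sqrt{w_1}$ which are not differentiable.
\end{example}

\begin{example}\label{exnec}
Let $S^3$ be the unit sphere of $\C^2$. The submanifold $S^3\times\R\subset\C^3$ is strongly pseudoconvex but not minimal, and $(Z,t)\mapsto(Z,t^{1/3})$ is a CR homeomorphism. The submanifold $S^3\times\C$ is minimal but degenerate, and $(Z,z)\mapsto(Z,z+f(Z))$ is a CR homeomorphism for every continuous CR function $f$ on $S^3$.
\end{example}

\subsection{CR functions and polynomial hulls}
For a compact set $L\subset\C^N$, let $\widehat L$ be its polynomial hull and $P(L)$ the uniform closure of the holomorphic polynomials on $L$. A map $f\in P(L)^k$ extends uniquely to an element of $P(\widehat L)^k$, still denoted by $f$. It is holomorphic in the interior of $\widehat L$, and $f(\widehat L)\subset\widehat{f(L)}$.

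Continuous CR functions are understood in the sense of distributions. By the Baouendi--Treves theorem \cite{bt}, such a function belongs to $P(L)$ for every sufficiently small compact neighborhood $L$ of $0$ in $M$. If the function is smooth, the polynomials may be chosen to converge in $\mathcal C^1$ \cite[Chapter II]{bch}. We use Tumanov's extension theorem in the following form.

\begin{theo}[\cite{tu88}]\label{theotu}
Assume that $M$ is minimal at $0$, and let $L$ be a compact neighborhood of $0$ in $M$. There are a neighborhood $U$ of $0$ in $\C^N$ and a nonempty open convex cone $\Gamma\subset\R^d$ such that $M\cap U\subset L$ and $\{Z\in U\ |\ \rho(Z)\in\Gamma\}\subset\widehat L$.
\end{theo}

The usual statement \cite[Theorem 8.1.1]{ber} is that all continuous CR functions on $L$ extend holomorphically to such a wedge. If $Z_0$ is in the wedge and $P$ is a polynomial with $|P(Z_0)|>\max_L|P|$, then $1/(P(Z_0)-P)$ does not extend. This gives the inclusion.

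\subsection{Discs attached along an arc}
We use discs attached to the conormal bundle along an arc only. They are a local version of the lifts of stationary discs. The following construction is standard and goes back to Pinchuk \cite{pi}.

\begin{lemma}\label{lemfill}
Let $L\subset\C^k$ be a smooth totally real submanifold of real dimension $k$. Let $P_0\in L$, $V\in T_{P_0}L\setminus\{0\}$, $\kappa>0$, and let $\Omega$ be a neighborhood of $P_0$. There are $\tau,\kappa',s_1,C>0$ with the following property. If $P\in L$, $|P-P_0|<s_1$, $0<s<s_1$ and $Q\in\B(P+isV,\kappa's)$, then there is a $C$-Lipschitz map $\bm f:\overline{\Delta^+}\to\Omega$, holomorphic in $\Delta^+$, such that
$$\bm f([-1,1])\subset L,\qquad \bm f(is/\tau)=Q,\qquad |\bm f(t+iy)-\bm f(t)-i\tau yV|<\kappa\tau y\ \text{ on }\Delta^+.$$
\end{lemma}
\begin{proof}
After an affine change of coordinates and a dilation by $1/\tau$, we have $P_0=0$, $V\in\R^k$ and $L=\{\im Z=\Phi(\re Z)\}$, where the $\mathcal C^3$ norm of $\Phi$ on a fixed large ball is $O(\tau)$. We also replace $s/\tau$ by $s$. A Cauchy integral provides a bounded linear operator $\mathcal S$, from $\mathcal C^{1,1/2}([-1,1],\R^k)$ to holomorphic maps of class $\mathcal C^{1,1/2}$ on $\overline{\Delta^+}$, with $\im\mathcal Su=u$ on $[-1,1]$ and $\re\mathcal Su(0)=0$. For $a,b\in\R^k$ with $|a|\le1$, $|b-V|\le1$, the equation $g=\mathcal S\Phi(a+tb+\re g)$ has a solution of norm $O(\tau)$, continuous in $(a,b)$, by the contraction principle. The map $\bm f=a+\zeta b+g$ sends $[-1,1]$ to $L$ and satisfies
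$$\bm f(0)=a+i\Phi(a),\qquad \bm f(t+iy)-\bm f(t)=iyb+O(\tau y).$$
Write $Q=P+isV+sQ_1$, and put $a=\re P+sa_1$, $b=V+b_1$. Then
$$(\bm f(is)-Q)/s=a_1+ib_1-Q_1+O(\tau).$$
By Brouwer's theorem this vanishes for some $|a_1+ib_1|\le C(\kappa'+\tau)$. It remains to take $\kappa'$ and $\tau$ small, and then $s_1$ small.
\end{proof}

We need two facts from potential theory. First, if $0<y\le1/4$ and $u$ is positive and harmonic on $\Delta^+\cap\{\im\zeta>y/2\}$, then
\begin{equation}\label{eqharn}
\int_{-1/2}^{1/2}u(t+iy)\,dt+y\max_{|t|\le1/2}u(t+iy)\le Cu(i/2).
\end{equation}
The second is due to Domar. We recall his proof to make the uniformity explicit.

\begin{lemma}[\cite{do}]\label{lemdomar}
If $u\ge0$ is subharmonic on $\Delta$ and $\iint_\Delta(\log^+u)^{3/2}\le A$, then $u$ is bounded on $\{|\zeta|\le1/2\}$ by a constant depending only on $A$.
\end{lemma}
\begin{proof}
Let $l_k$ be the area of $\{e^{k-1}\le u<e^{k+1}\}$. Then $\sum_{k\ge2}k^{3/2}l_k\le CA$, so that $\sum_{k\ge k_0}\sqrt{l_k}\le C\sqrt A\,k_0^{-1/4}$. If $u(\zeta)\ge e^k$, the mean value inequality forces $u\ge e^{k+1}$ at some point within distance $2\sqrt{l_k}+2^{-k}$ of $\zeta$. If this process could be started in $\{|\zeta|\le1/2\}$ with $k_0$ large in terms of $A$, then $u$ would be unbounded on a compact subset of $\Delta$.
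\end{proof}

\subsection{Almost holomorphic functions}
Let $\A$ be the algebra of smooth functions $u$, defined on some $\Delta^+_r$, such that every derivative of $u$ is $O(y^{-k})$ for some $k$, and every derivative of $\bar\partial u$ is $O(y^k)$ for all $k$. A family in $\A$ is {\it bounded} if $r$ and all these bounds are uniform. We shrink $r$ freely.

Subtracting a Cauchy transform of $\bar\partial u$, we see that $u$ is the sum of a holomorphic function of polynomial growth and a function which is smooth on a full disc. Hence the following classical facts hold in $\A$, uniformly on bounded families. We say that $u$ has bounded $L^p$ means if $\sup_y\int|u(t+iy)|^pdt<\infty$.
\begin{enumerate}[({A}1)]
\item $u$ has a boundary distribution $\mathrm bu$ on the real axis. For every cutoff function $\chi$, the Fourier transform of $\chi\,\mathrm bu$ decreases rapidly at $-\infty$.
\item If $\mathrm bu$ is bounded, so is $u$. If $\mathrm bu$ is smooth, or real, then $u$ is smooth up to the real axis.
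\item If $u$ has bounded $L^p$ means, $1<p<\infty$, then $u(t+iy)\to\mathrm bu(t)$ almost everywhere and in $L^p$.
\item If $u$ takes its values in the sector $|\arg u|\le\pi/(4p)$, $p\geq 1$, then it has bounded $L^p$ means.
\end{enumerate}
For (A4), add a constant so that the holomorphic part takes its values in the same sector, and apply \eqref{eqharn} to the real part of its $p$-th power.

\begin{lemma}\label{lemdiv}
If $u\in\A$ and $\mathrm bu=t^kg$ with $g$ bounded, then $\zeta^{-k}u\in\A$ and $\mathrm b(\zeta^{-k}u)=g$.
\end{lemma}
\begin{proof}
Since $|\zeta|\ge y$, we have $\zeta^{-k}u\in\A$. The distribution $\mathrm b(\zeta^{-k}u)-g$ is annihilated by $t^k$, so its Fourier transform is a polynomial. This polynomial tends to $0$ at $-\infty$ by (A1) and the Riemann--Lebesgue lemma.
\end{proof}

The next lemma is a version of the smooth reflection principle \cite{pk}.

\begin{lemma}\label{lemrefl}
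Let $L\subset\C^k$ be a smooth totally real submanifold through $0$. Consider a bounded family of maps $u\in\A^k$ whose boundary values are continuous and lie in a sufficiently small neighborhood of $0$ in $L$. Then, on a fixed interval around $0$, the maps $\mathrm bu$ are smooth and uniformly bounded in every $\mathcal C^l$.
\end{lemma}
\begin{proof}
In suitable linear coordinates, $L$ is contained in a graph $\im Z=\Phi(\re Z)$ with $d\Phi(0)=0$. Let $\Pi$ be the projection onto negative frequencies. For a compactly supported function $g$ we have $g=\Pi g+\overline{\Pi(g-2i\im g)}$. By the theorem of M. Riesz,
\begin{equation}\label{eqriesz}
\|g\|_p\le2\|\Pi g\|_p+C\|\im g\|_p,\qquad p=2,4.
\end{equation}
Write $f=\mathrm bu$, and let $\delta$ denote a difference quotient. We apply \eqref{eqriesz} to $g=\chi\,\delta f^{(l)}$. By (A1), $\|\Pi g\|_p$ is bounded independently of the step.

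For $l=0$ we have $|\im\delta f|\le\|d\Phi\|_\infty|\delta f|$, so the last term of \eqref{eqriesz} can be absorbed. This gives $f'\in L^4_{\rm loc}$. Now let $l\ge1$ and assume that $f\in H^l_{\rm loc}$. Differentiating $\im f=\Phi(\re f)$, we see that $\im\delta f^{(l)}-d\Phi(\re f)\re\delta f^{(l)}$ is bounded in $L^2_{\rm loc}$. For $l=1$ this follows from $f'\in L^4_{\rm loc}$, and for $l\ge2$ from $f\in \mathcal C^{l-1}\cap H^l_{\rm loc}$. Absorbing again, we get $f\in H^{l+1}_{\rm loc}$. All the bounds are uniform.
\end{proof}

\subsection{Contours}
Let $\Theta$ be a polynomial on $\C^k$ whose coefficients depend continuously on a parameter, and let $\omega$ be a polynomial holomorphic $k$-form. A {\it contour} is a continuous map $\Sigma$ from a closed $k$-dimensional cell $\mathcal B$ to $\C^k$. Two contours are {\it $A$-equivalent} if they are joined by a homotopy during which $\re\Theta>A$ on the image of $\partial\mathcal B$.

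The form $e^{-m\Theta}\omega$ is closed. By Stokes' theorem, its integrals over two smooth $A$-equivalent contours differ by $O(e^{-mA})$ as $m\to\infty$. Continuous homotopies can be approximated by smooth ones. Hence, if a smooth contour $\Sigma_0$ is $A$-equivalent to a contour on which $\re\Theta>A'$, then
\begin{equation}\label{eqcont}
\int_{\Sigma_0}e^{-m\Theta}\omega=O(e^{-mA}+e^{-mA'}),
\end{equation}
uniformly for nearby values of the parameter. The area of the second contour only affects the constant, not the exponential rate. This is why no modulus of continuity will be needed.

\section{Lifts of CR homeomorphisms}

In this section, $F:M\to M'$ is a homeomorphism with CR components between smooth generic submanifolds of $\C^N$, and $G=F^{-1}$. The two submanifolds have the same codimension $d$. We assume that $F(0)=0$, and that $M$ and $M'$ are given as in \eqref{eqred} by $\rho$ and by $\rho'=\im w-\psi(z,\re w)$. We write $\Xi'$ and $S'$ for the objects attached to $M'$, and $DF$ for the complex Jacobian matrix of $F$.

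\subsection{The inverse map}
The following result requires neither minimality nor nondegeneracy.

\begin{theo}\label{theoinv}
The map $G$ is CR.
\end{theo}
\begin{proof}
Choose a compact neighborhood $L$ of $0$ in $M$ with $F\in P(L)^N$. For $x\in\R^N$ and $b\in\R^n$, let $X'_b(x)$ be the point of $M'$ with real part $x$ and with $\im z=b$. Fix $r>0$ such that $|d\psi|\le1/10$ and $G(X_b'(x))\in L$ whenever $|x|,|b|\le r$. Then
\begin{equation}\label{eqgauss}
\begin{aligned}
\re[X'_b(x)-X'_b(x_0)]^2&\ge|x-x_0|^2/2&&\text{for }|x|,|x_0|,|b|\le r,\\
\re[X'_b(x)-Z']^2&\ge r^2/2&&\text{for }|x|=r,\ \ |b|,|Z'|\le r/10.
\end{aligned}
\end{equation}
Let $\Sigma_b$ be the contour $x\mapsto G(X'_b(x))$, $|x|\le r$.

Let $g$ be an analytic disc attached to $M'$ with $|g|\le r/10$. We claim that $G\circ g$ extends holomorphically from $\partial\Delta$ to $\Delta$. Otherwise, by Wermer's maximality theorem \cite{wer}, the polynomials in $\zeta$ and $G(g(\zeta))$ are dense in $\mathcal C(\partial\Delta)$. So there is a polynomial $P$ with $\re\big(\zeta P(\zeta,G(g(\zeta)))\big)\ge3/4$ on $\partial\Delta$. Put
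$$\Theta_\zeta(Z)=\zeta P(\zeta,Z)+\Lambda[\Phi(Z)-g(\zeta)]^2,$$
where $\Lambda>0$ and $\Phi$ is a polynomial map. Take first $\Lambda$ large, and then $\Phi$ close to $F$ on $L$. By \eqref{eqgauss}, for every $\zeta\in\partial\Delta$ we then have $\re\Theta_\zeta>1$ on the boundary of all the $\Sigma_b$ with $|b|\le r/10$, and $\re\Theta_\zeta>1/2$ on the whole of $\Sigma_b$ when $b$ is the imaginary part of the $z$-component of $g(\zeta)$.

Let $\Sigma$ be a close smooth approximation of $\Sigma_0$, and let
$$I_m(\zeta)=\int_\Sigma e^{-m\Theta_\zeta}\,d\Phi_1\wedge\cdots\wedge d\Phi_N.$$
This function is holomorphic on $\Delta$ and continuous on $\overline\Delta$. By \eqref{eqcont}, $I_m=O(e^{-m/2})$ uniformly on $\partial\Delta$. On the other hand, $I_m(0)$ is the integral of $e^{-m\Lambda[Z'-g(0)]^2}dZ'$ over $\Phi\circ\Sigma$. This contour is close to $X'_0$, and a linear homotopy makes it $A$-equivalent, with $A>0$, to $x\mapsto x+i\im g(0)$. Hence $I_m(0)\sim(\pi/m\Lambda)^{N/2}$. This contradicts the maximum principle and proves the claim.

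We conclude by a Morera argument. Fix $z^0\in\C^n$. For small $a=(z,u)$ and $\eps$, Bishop's equation \cite[Chapter VI]{ber} gives a disc $g_{a,\eps}$ attached to $M'$, depending smoothly on $(a,\eps)$, whose first component is $z+\eps\zeta z^0$ and whose second component has real part $u$ at $\zeta=0$. For $\zeta\in\partial\Delta$, the map $a\mapsto g_{a,\eps}(\zeta)$ is a local diffeomorphism of $M'$. It is the identity for $\eps=0$, and its derivative in $\eps$ there is $\zeta\mathcal L+\bar\zeta\overline{\mathcal L}$, where $\mathcal L$ is the $(1,0)$ vector field on $M'$ with $z$-component $z^0$. For a test function $\chi$, the claim gives
$$\int\!\!\int_{\partial\Delta}G(g_{a,\eps}(\zeta))\chi(a)\,d\zeta\,da=0.$$
Changing variables in $a$ and differentiating at $\eps=0$, we obtain $\int G\operatorname{div}(\chi\overline{\mathcal L})\,da=0$. Thus $\overline{\mathcal L}G=0$ near $0$, and $0$ was an arbitrary point of $M'$.
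\end{proof}

\subsection{The lift over a wedge}\label{secset}
From now on, we assume that $M$ and $M'$ are minimal at $0$ and that $M$ is strongly Levi nondegenerate at $0$. We make several choices, and their order matters. Put
$$\theta_0=\frac\pi2-\frac{\pi}{16d},\qquad\beta=\frac{\cos\theta_0}3.$$
The letter $\sigma$ always denotes a number $e^{i\theta}$ with $|\theta|\le\theta_0$. For $b,g\in\R^d$ we have
\begin{equation}\label{eqsig}
\re\big(\sigma[b+ig]^2\big)\ge\beta|b|^2-\beta^{-1}|g|^2.
\end{equation}

\vspace{0.3cm}\noindent{\it The phase on the source.}
Choose $c_0\in\R^d$ and linear coordinates $z=(z_+,z_-)$ such that $\sum c_{0,j}\,{}^t\bar zA_jz=|z_+|^2-|z_-|^2$. One of the two groups of variables may be absent. Put $\xi_0=c_0\Xi(0)$. For points $Z=(z,w)$, $Z_0=(z_0,w_0)$, $Z_1=(z_1,w_1)$, and for $\lambda\in\C^n$, $\xi\in\C^N$, let
\begin{align*}
q(Z,Z_1;Z_0)&=(z_+-z_{0,+},\ z_{1,-}-z_{0,-})\in\C^n,\\
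\Theta_0(Z,Z_1,\lambda;Z_0,\xi)&=\xi\cdot(Z_1-Z)+\lambda\cdot q(Z,Z_1;Z_0)+[w-w_0]^2+[w_1-w_0]^2.
\end{align*}
For $\lambda=2\bar q$ and bounded arguments, we have
\begin{equation}\label{eqdiag}
\Theta_0=2|z-z_0|^2+2[w-w_0]^2+O(|Z_1-Z|).
\end{equation}

\begin{lemma}\label{lemsign}
There is a compact neighborhood $M_0$ of $0$ in $M$ such that, if $Z=X(a)$, $Z_1=X(a_1)$ and $x=X(a_0)$ belong to $M_0$, if $c$ is close to $c_0$, and if $\lambda=2\overline{q(Z,Z_1;x)}$, then
$$\re\Theta_0(Z,Z_1,\lambda;x,c\,\Xi(x))\ge\tfrac12|a-a_0|^2.$$
\end{lemma}
\begin{proof}
Write $a-a_0=(\alpha_+,\alpha_-,\alpha_u)$, $a_1-a_0=(\alpha_{1,+},\alpha_{1,-},\alpha_{1,u})$, and $\xi=c\,\Xi(x)$. Then
$$\re\xi\cdot(Z-x)=c\cdot\big(\varphi(a)-\varphi(a_0)-d\varphi(a_0)(a-a_0)\big),$$
and similarly for $Z_1$. Up to errors which are small compared with $|a-a_0|^2+|a_1-a_0|^2$, the real parts of the four terms of $\Theta_0$ are therefore
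$$|\alpha_{1,+}|^2-|\alpha_{1,-}|^2-|\alpha_+|^2+|\alpha_-|^2,\qquad2|\alpha_+|^2+2|\alpha_{1,-}|^2,\qquad|\alpha_u|^2,\qquad|\alpha_{1,u}|^2.$$
Their sum is $|a-a_0|^2+|a_1-a_0|^2$.
\end{proof}

\noindent{\it Displacements on the target.}
By Theorem \ref{theoinv}, there is a compact neighborhood $M'_0$ of $0$ in $M'$ with $G(M_0')\subset M_0$ and $G\in P(M'_0)^N$. Let $U'$ and $\Gamma'$ be given by Theorem \ref{theotu} for $M_0'$. Choose a unit vector $e'$ and $0<\kappa_1<1$ with $\B(e',\kappa_1)\subset\Gamma'$, and put $\kappa_2=\beta\kappa_1/4$. Let $M'_1\subset M'\cap U'$ be a compact neighborhood of $0$ near which $|d\psi|<\kappa_2$.

Fix $h\in\C^N$, and let $\eps>0$ be small in terms of $h$. For $x'\in M'_1$ and $b\in\R^d$ with $|b|\le\sqrt\eps$, define
$$g_0(x',b)=-\rho'\big(x'+\eps h+(0,b)\big),\qquad g_1(b)=2\kappa_1^{-1}\big(\kappa_2|b|+2\eps|h|\big)e'.$$
Since $|g_0|\le\kappa_2|b|+2\eps|h|$, we have $g_1-g_0\in\Gamma'\cup\{0\}$. Let $g=(1-\nu)g_0+\nu g_1$ with $0\le\nu\le1$, and $\eta=b+ig$. Then $\rho'(x'+\eps h+(0,\eta))=\nu(g_1-g_0)$. Together with \eqref{eqsig}, this gives
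\begin{equation}\label{eqdispl}
x'+\eps h+(0,\eta)\in\widehat{M'_0},\qquad\re\big(\sigma[\eta]^2\big)\ge\tfrac\beta2|b|^2-C\eps^2|h|^2.
\end{equation}
For $\nu=0$ the displaced point lies in $M_0'$. For $\nu=1$ the displacement does not depend on $x'$. Since hulls commute with translations, \eqref{eqdispl} then holds for all $x'\in\widehat{M'_1}$.

\vspace{0.3cm}\noindent{\it The wedge on the source.}
Let $M_1\subset M_0$ be a compact neighborhood of $0$ with $F(M_1)\subset M'_1$ and $F\in P(M_1)^N$. Then $F(\widehat{M_1})\subset\widehat{M'_1}$. The identity $G\circ F={\rm id}$ holds on $M_1$, hence on $\widehat{M_1}$. By Theorem \ref{theotu}, there are a unit vector $e\in\R^d$ and numbers $0<r<1/2$, $0<\kappa<1/10$ such that, with $v=(0,ie)$,
$$W:=\bigcup_{|a|\le r,\ 0<s\le r}\B(X(a)+sv,4\kappa s)\subset\widehat{M_1}.$$
We may assume that $X(a)\in M_1$ and $|d\varphi(a)|\le1/10$ for $|a|\le r$. We write $W(a,s)=\B(X(a)+sv,\kappa s)$. If $Z\in W(a,s)$, then $|a|+s\le C|Z|$.

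The map $F$ is holomorphic and injective on $W$, so $DF$ is invertible there. Put $K=(DF)^{-1}$. The {\it lift} of $F$ is the holomorphic map $(Z,\xi)\mapsto(F(Z),Y(Z,\xi))$, where
$$Y=(Y_z,Y_w)=\xi K(Z).$$
At this stage we do not even know that $K$ has polynomial growth.

\begin{lemma}\label{lemlip}
If $Z\in W(a,s)$ and $F(Z)+V\in\widehat{M'_0}$, then
$$|G(F(Z)+V)-Z|\le Cs^{-2}(1+\|K(Z)\|)^2|V|.$$
\end{lemma}
\begin{proof}
Put $k=1+\|K(Z)\|$. The second derivatives of $F$ are $O(s^{-2})$ on $\B(Z,\kappa s)$. Hence $\|K(Z)DF-I\|\le1/2$ on $\B(Z,\varrho)$, where $\varrho=s^2/(Ck)$. So $F$ has a $2k$-Lipschitz inverse on $\B(F(Z),\varrho/2k)$, and this inverse is $G$. This proves the lemma when $|V|<\varrho/2k$. For larger $V$ it follows from the boundedness of $G$.
\end{proof}

Accordingly, for small $a_0$ and $s$ we put
$$\mu(a_0,s)=\sup\Big\{s'^{-2}(1+\|K(Z)\|)^2\ \Big|\ Z\in W(a,s'),\ |a|\le r,\ s'=s+\tfrac1{10}|a-a_0|\Big\}.$$
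The boundary behavior of the lift will be read from the pluriharmonic functions
$$u_{h,\sigma}(Z,\xi)=\re\Big(\frac{[Y_w]^2}{4\sigma}-Y\cdot h\Big).$$

\subsection{A plurisubharmonic function}
The next proposition shows that $u_{h,\sigma}$ is dominated, in the limit, by functions which are defined across the conormal bundle and are controlled on it.

\begin{prop}\label{proppsh}
There is a ball $\Omega\subset\C^{2N}$ centered at $(0,\xi_0)$ with the following property. For all $h$ and $\sigma$, and all sufficiently small $\eps>0$, there is a plurisubharmonic function $U_\eps$ on $\Omega$ such that:
\begin{enumerate}[i.]
\item for $(x,\xi)\in N^*M\cap\Omega$, we have $U_\eps(x,\xi)\le2\beta^{-1}|d\rho'(F(x))h|^2+o(1)$, uniformly as $\eps\to0$;
\item for $(Z_0,\xi)\in\Omega$ with $Z_0\in W(a_0,s)$, we have $U_\eps(Z_0,\xi)\le C(\mu(a_0,s)^2+|h|^2)$;
\item for the same points, $\liminf_{\eps\to0}U_\eps(Z_0,\xi)\ge u_{h,\sigma}(Z_0,\xi)$.
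\end{enumerate}
The constant $C$ does not depend on $h$, $\sigma$ or $\eps$.
\end{prop}

\begin{proof}
Let $r_1\ll r$ be the radius of $\Omega$, to be fixed in Step 1. The variables of integration are $(Z,\lambda,\eta)\in\C^N\times\C^n\times\C^d$, a space of dimension $2n+2d$. On the compact set where $Z\in\widehat{M_1}$, $|\eta|\le1$ and $F(Z)+\eps h+(0,\eta)\in\widehat{M'_0}$, define
$$Z_1=G\big(F(Z)+\eps h+(0,\eta)\big),\qquad\Theta=\Theta_0(Z,Z_1,\lambda;Z_0,\xi)+\frac\sigma\eps[\eta]^2.$$
On this set, $Z_1$ is a uniform limit of polynomials in $(Z,\eta)$. Replacing $Z_1$ by a polynomial within $\eps^2$ of it, we obtain a polynomial $\Theta^\eps$ in all the variables, including the parameters $(Z_0,\xi)$. For bounded $\lambda$ we have $\Theta^\eps=\Theta+O(\eps^2)$ on this set.

\vspace{0.3cm}\noindent{\it Step 1: the contours.}
All our contours are defined on the $(2n+2d)$-dimensional cell
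$$\mathcal B=\{(a,b)\in\R^{2n+d}\times\R^d\ |\ |a|\le r,\ |b|\le\sqrt\eps\}.$$
For $|Z_*|\le r_1$, the {\it boundary contour} $\Sigma(Z_*)$ is given by
$$Z=X(a),\qquad\eta=b+ig_0(F(Z),b),\qquad\lambda=2\overline{q(Z,Z_1;Z_*)}.$$
On it, both $Z$ and $Z_1$ lie in $M_0$. For $Z_0\in W(a_0,s)$ with $|Z_0|\le r_1$, the {\it interior contour} $\Sigma^+(Z_0)$ is given by
$$Z=X(a)+\big(Z_0-X(a_0)\big)+\tfrac1{10}|a-a_0|\,v,\qquad\eta=b+ig_1(b),\qquad\lambda=2\overline{q(Z,Z_1;Z_0)}.$$
On it, $Z\in W(a,s')$ with $s'=s+|a-a_0|/10$.

We join $\Sigma(0)$ to $\Sigma(Z_0)$ by moving $Z_*$ along a segment. We join $\Sigma(Z_0)$ to $\Sigma^+(Z_0)$ by moving first $\im\eta$ linearly from $g_0$ to $g_1$, and then $Z$ linearly, with $\lambda$ always given by the same formula. By \eqref{eqdispl}, $Z_1$ is defined throughout these homotopies. Since the displacement is $O(\sqrt\eps)$ and $G$ is uniformly continuous, $|Z_1-Z|=o(1)$ as $\eps\to0$. Also $(z,\re w)=a+O(r_1)$ and $|\im w|\le|a|/5+O(r_1)$. Hence \eqref{eqdiag} and \eqref{eqdispl} give
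$$\re\Theta^\eps\ge|a|^2+\frac{\beta|b|^2}{2\eps}-Cr_1-o(1)$$
during the homotopies, for every value of the parameters in $\Omega$. Put $A=\frac12\min(r^2,\beta/2)$, and fix $r_1$ so small that $Cr_1<A$. Then, for small $\eps$, all these contours are $A$-equivalent.

Let $\Sigma$ be a close smooth approximation of $\Sigma(0)$, and let
$$I_m(Z_0,\xi)=\int_\Sigma e^{-m\Theta^\eps}\,dZ\wedge d\lambda\wedge d\eta,\qquad U_\eps=\Big(\limsup_{m\to\infty}\frac{\log|I_m|}{m\eps}\Big)^*,$$
where the star denotes upper semicontinuous regularization. The functions $I_m$ are entire, and the functions $m^{-1}\log|I_m|$ are locally uniformly bounded from above. So $U_\eps$ is plurisubharmonic, or identically $-\infty$, which iii will exclude. The estimate \eqref{eqcont} is uniform for nearby parameters. It therefore shows that, for $A'\geq 0$,
\begin{equation}\label{equpper}
U_\eps(Z_0,\xi)\le A'\quad\text{if}\quad\re\Theta^\eps\ge-\eps A'\ \text{ on one of the above contours.}
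\end{equation}

\noindent{\it Step 2: proof of i.}
Let $Z_0=x=X(a_0)$, and use $\Sigma(x)$. We have $|g_0|\le|\rho'(F(Z)+\eps h)|+\kappa_2|b|$. By Lemma \ref{lemsign} and \eqref{eqsig},
$$\re\Theta^\eps\ge\tfrac12|a-a_0|^2-2\beta^{-1}\eps\,|d\rho'(F(Z))h|^2-O(\eps^2).$$
The right-hand side is positive if $|a-a_0|\ge\eps^{1/3}$. Otherwise $d\rho'(F(Z))=d\rho'(F(x))+o(1)$, by continuity of $F$. Now apply \eqref{equpper}.

\vspace{0.3cm}\noindent{\it Step 3: proof of ii.}
Use $\Sigma^+(Z_0)$, and write $\mu=\mu(a_0,s)$. On this contour, $Z-Z_0$ has the same $z$-component and the same $\re w$-component as $a-a_0$, while $|\im(w-w_0)|\le|a-a_0|/5$. By Lemma \ref{lemlip}, $|Z_1-Z|\le C\mu(|b|+\eps|h|)$. Thus \eqref{eqdiag} and \eqref{eqdispl} give
\begin{equation}\label{eqcoer}
\re\Theta^\eps\ge|a-a_0|^2+\frac{\beta|b|^2}{4\eps}-C\eps(\mu^2+|h|^2).
\end{equation}
We conclude again by \eqref{equpper}.

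\vspace{0.3cm}\noindent{\it Step 4: proof of iii.}
Fix $(Z_0,\xi)$. In this step the constants may depend on this point and on $h$. We rescale by
$$Z=Z_0+\sqrt\eps\,(\tilde z,\tilde w),\qquad\lambda=\sqrt\eps\,\tilde\lambda,\qquad\eta=\eps\tilde\eta.$$
The map $F$ is biholomorphic near $Z_0$. So $Z_1$ is defined on any bounded set of the new variables once $\eps$ is small, and $Z_1-Z=\eps K(Z_0)(h+(0,\tilde\eta))+O(\eps^{3/2})$ there. Hence $\Theta^\eps/\eps$ converges, locally uniformly on $\C^{2n+2d}$, to
$$\Theta_\infty=Y\cdot h+Y_w\cdot\tilde\eta+\sigma[\tilde\eta]^2+\tilde\lambda\cdot\tilde z+2[\tilde w]^2,\qquad Y=\xi K(Z_0).$$
This quadratic polynomial has a unique critical point, which is nondegenerate:
$$\tilde z=\tilde\lambda=0,\qquad \tilde w=0,\qquad\tilde\eta=\tilde\eta_0:=-Y_w/2\sigma.$$
The real part of its critical value is $-u_{h,\sigma}(Z_0,\xi)$.

Write $a=a_0+\sqrt\eps\,\alpha$ with $\alpha=(\alpha_z,\alpha_u)$, and $b=\eps\tilde b$. Put $A'=1-u_{h,\sigma}(Z_0,\xi)$. By \eqref{eqcoer}, if $R$ is large then $\re\Theta^\eps>\eps A'$ on the part of $\Sigma^+(Z_0)$ where $|(\alpha,\tilde b)|\ge R$. On the ball $|(\alpha,\tilde b)|\le R$, the contour converges uniformly to a contour on which
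\begin{gather*}
\tilde z=\alpha_z,\qquad\tilde\lambda=2\bar\alpha_z,\qquad\re\tilde w=\alpha_u,\qquad|\im\tilde w|\le|\alpha|/5,\\
\re\tilde\eta=\tilde b,\qquad|\im\tilde\eta|\le\tfrac\beta2|\tilde b|+C.
\end{gather*}
Join it linearly to the flat contour
$$\tilde z=\alpha_z,\qquad\tilde\lambda=2\bar\alpha_z,\qquad\tilde w=\alpha_u,\qquad\tilde\eta=\tilde\eta_0+\tilde b.$$
By \eqref{eqsig}, $\re\Theta_\infty\ge|\alpha|^2+\frac\beta2|\tilde b|^2-C$ during this homotopy. We fix $R$ so large that this exceeds $A'+1$ for $|(\alpha,\tilde b)|=R$. On the flat contour, $\Theta_\infty$ equals its critical value plus $2|\alpha|^2+\sigma|\tilde b|^2$.

For small $\eps$, the polynomial $\Theta^\eps/\eps$ has a nondegenerate critical point near that of $\Theta_\infty$. Call its critical value $\vartheta_\eps$, so that $\re\vartheta_\eps\to-u_{h,\sigma}(Z_0,\xi)$. Let $\Sigma^\flat$ be the translate of the flat contour through this critical point. Since $\Theta^\eps/\eps$ converges together with its derivatives, the Hessian of $\re\Theta^\eps$ is positive definite on all of $\Sigma^\flat$. By the above homotopies, and because $\eps A'<A$ for small $\eps$,
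$$I_m(Z_0,\xi)=\int_{\Sigma^\flat}e^{-m\Theta^\eps}\,dZ\wedge d\lambda\wedge d\eta+O(e^{-m\eps A'}).$$
The volume form restricts to a nonzero constant on $\Sigma^\flat$. By Laplace's method, the integral is asymptotic to a nonzero constant times $m^{-(n+d)}e^{-m\eps\vartheta_\eps}$. As $\re\vartheta_\eps<A'$, the error term is negligible. Hence $U_\eps(Z_0,\xi)\ge-\re\vartheta_\eps$, which proves iii.
\end{proof}

\subsection{Boundary behavior of the lift}
Let $T_0=(0,e)\in\R^{2n+d}$ and $P_0=(0,\xi_0)$. Let $V$ be the velocity at $t=0$ of the curve $(X(tT_0),c_0\Xi(X(tT_0)))$ in $N^*M$. The first component of $iV$ is $v$. By Lemma \ref{lemtr}, we may apply Lemma \ref{lemfill} to $N^*M$, $P_0$, $V$, $\kappa$ and $\Omega$. We obtain $\tau$, $\kappa'\le\kappa$ and $s_1\le\tau/16$. Put
$$\mathcal W=\bigcup\ \B(P+isV,\kappa's),\qquad P\in N^*M,\quad|P-P_0|<s_1,\quad0<s<s_1.$$

\begin{prop}\label{propbd}
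\begin{enumerate}[i.]
\item We have $u_{h,\sigma}\le C$ on $\mathcal W$, for all $|h|\le1$ and all $\sigma$.
\item If $P=(x,\xi)\in N^*M$, $|P-P_0|<s_1$ and $h\in\C^N$, then
$$\limsup_{s\to0}\ \sup_{\B(P+isV,\kappa's)}u_{h,1}\le2\beta^{-1}|d\rho'(F(x))h|^2.$$
\item For small $a$ and $s$, we have $\|K\|\le Cs^{-C}$ on $\B(X(a)+sv,\kappa's/4)$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\bm f=(f,\tilde f)$ be one of the discs of Lemma \ref{lemfill}. Write $f(t)=X(a(t))$ for real $t$, so that $f(t+iy)\in W(a(t),\tau y)$. The constants below do not depend on the disc. We first claim that
\begin{equation}\label{eqint}
\iint_{\Delta^+_{1/4}}\big(\log\mu(a(t),\tau y)\big)^{3/2}\,dt\,dy\le C.
\end{equation}

By the Cauchy estimates, $\|DF\|\le C/s$ on $W(a,s)$. So the harmonic function $j=\log|\det DF\circ f|$ is at most $C\log(2/y)$. Moreover $j(i/2)\ge-C$, since $f(i/2)$ stays in a compact subset of $W$. Apply \eqref{eqharn} to $C\log(4/y)-j$. For $y\le1/4$, the $L^1$ and $L^\infty$ norms of $j(\cdot+iy)$ on $[-1/2,1/2]$ are then at most $C\log(1/y)$ and $Cy^{-1}\log(1/y)$ respectively. Hence
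\begin{equation}\label{eqj}
\|j(\cdot+iy)\|_{L^{3/2}}\le Cy^{-1/3}\log(1/y).
\end{equation}
Consider a point $Z\in W(a,s')$ occurring in the definition of $\mu(a(t),\tau y)$. Thus $s'\ge\tau y$ and $|a-a(t)|\le10s'$. If $s'\ge\tau/4$, then $Z$ lies in a fixed compact subset of $W$. Otherwise choose $k\ge0$ with $2^k\tau y\le s'<2^{k+1}\tau y$. Then $Z$ is joined to $f(t+i2^ky)$ by a chain of a bounded number of balls $W(a'',s'')$ with $s''$ comparable to $s'$. Harnack's inequality for $C\log(1/s')-\log|\det DF|$, followed by Cramer's rule, gives
$$\log\mu(a(t),\tau y)\le C\log(1/y)+C\sum_{k\ge0,\ 2^ky<1/4}|j(t+i2^ky)|.$$
By \eqref{eqj}, the $L^{3/2}$ norm in $t$ of the right-hand side is at most $Cy^{-1/3}\log(1/y)$. This proves \eqref{eqint}.

Now let $C_h=1+8\beta^{-1}|h|^2$. By Proposition \ref{proppsh}.i and upper semicontinuity, for small $\eps$ the function $\max(U_\eps\circ\bm f-C_h,0)$ vanishes near the real axis. Extended by $0$ to the lower half-disc, it is subharmonic. By Proposition \ref{proppsh}.ii, \eqref{eqint} and Lemma \ref{lemdomar}, we obtain
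\begin{equation}\label{equnif}
U_\eps\circ\bm f\le C'_h\quad\text{on }\overline{\Delta^+_{1/8}}.
\end{equation}
Here $C_h'$ is independent of $\eps$, $\sigma$ and $\bm f$, and is bounded for $|h|\le1$. Every point of $\mathcal W$ has the form $\bm f(is/\tau)$, so i follows from Proposition \ref{proppsh}.iii.

For ii, fix $0<t_1\le1/8$ and apply the maximum principle on $\Delta^+_{t_1}$. The harmonic measure of the half-circle at $iy$ is at most $Cy/t_1$. Using Proposition \ref{proppsh}.i on the diameter and \eqref{equnif} on the half-circle, and letting $\eps\to0$, we get
$$u_{h,1}(\bm f(is/\tau))\le2\beta^{-1}\max_{|t|\le t_1}|d\rho'(F(f(t)))h|^2+CC'_h\,s/t_1.$$
Since $|f(t)-x|\le C(s+t_1)$ for $|t|\le t_1$, it suffices to let $s\to0$ and then $t_1\to0$.

Finally, taking the supremum over $|h|\le1$ in i gives
\begin{equation}\label{eqY}
|Y|\le C-\tfrac14\re[Y_w]^2\quad\text{on }\mathcal W.
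\end{equation}
The right-hand side is a nonnegative pluriharmonic function. By Harnack's inequality along the rays $P+isV$, it is $O(s^{-C})$ on $\B(P+isV,\kappa's/2)$ for $P$ near $P_0$. So, for $Z$ as in iii, we have $|\xi K(Z)|\le Cs^{-C}$ for all $\xi$ in a ball of radius $\kappa's/4$. This proves iii.
\end{proof}

We now restrict the lift to curves. Extend $X$ and $\Xi\circ X$ smoothly to a neighborhood of $0$ in $\C^{2n+d}$, so that their $\bar\partial$ vanish to infinite order on $\R^{2n+d}$. Fix $T\in\R^{2n+d}$ close to $T_0$. For small $a$ and $\zeta$, let $\gamma_a(\zeta)$ and $\Xi_a(\zeta)$ be the values of these extensions at $a+\zeta T$. By Taylor's formula, for $c\in\R^d$ close to $c_0$ and $y>0$,
\begin{equation}\label{eqcurve}
(\gamma_a,c\,\Xi_a)(t+iy)\in\B\big((\gamma_a,c\,\Xi_a)(t)+iyV,\ \kappa'y/8\big).
\end{equation}
Put $F_a=F\circ\gamma_a$, and define the $d\times N$ matrix $\Y_a=(\Y_{a,z},\Y_{a,w})$ by
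\begin{equation}\label{eqYa}
\Y_a\cdot DF(\gamma_a)=\Xi_a,\qquad\text{that is,}\qquad\Y_a=\Xi_aK(\gamma_a).
\end{equation}
By Proposition \ref{propbd}.iii and the Cauchy estimates, the entries of $F_a$ and $\Y_a$ form bounded families in $\A$. The map $F_a$ is continuous up to the real axis. The next corollary says that the lift sends $N^*M$ to $N^*M'$.

\begin{cor}\label{corcon}
The matrices $\Y_a$ have uniformly bounded $L^{4d}$ means. For almost every $t$, there is a real $d\times d$ matrix $\Lambda_a(t)$ such that $\mathrm b\Y_a(t)=\Lambda_a(t)\,\Xi'(F_a(t))$.
\end{cor}
\begin{proof}
Let $c$ be close to $c_0$. By \eqref{eqcurve}, we may apply Proposition \ref{propbd} to $Y=c\,\Y_a$. Its first point, with $h=0$ and $\sigma=e^{\pm i\theta_0}$, shows that $C-[Y_w]^2$ takes its values in the sector $|\arg|\le\pi/(16d)$, for $C$ large. By (A4) and \eqref{eqY}, $Y$ has bounded $L^{4d}$ means.

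Let $t$ be a point where $Y(t+iy)\to\mathrm bY(t)$, and let $h$ be tangent to $M'$ at $F_a(t)$. Proposition \ref{propbd}.ii gives $\re(\mathrm bY(t)\cdot h)\ge\frac14\re[\mathrm bY_w(t)]^2$. This remains true if $h$ is multiplied by any real number, so $\re(\mathrm bY(t)\cdot h)=0$. Hence $\mathrm bY(t)$ is conormal to $M'$. It remains to choose $d$ linearly independent vectors $c$.
\end{proof}

\subsection{Smoothness}
We can now prove the following statement, which contains Theorem \ref{theomain}.

\begin{theo}\label{theosmooth}
Assume that $M$ and $M'$ are minimal at $0$, that $M$ is strongly Levi nondegenerate at $0$, and that $M'$ satisfies $\bbb$. Then $F$ is a smooth diffeomorphism near $0$. If $M$ and $M'$ are real-analytic, then $F$ extends biholomorphically to a neighborhood of $0$.
\end{theo}

\begin{proof}
We have $S'=(\Xi'_w)^{-1}\Xi'_z$, and so Corollary \ref{corcon} gives $\mathrm b\Y_{a,z}=\mathrm b\Y_{a,w}\,S'(F_a)$. The aim is to divide by $\Y_{a,w}$ within $\A$.

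For small $a$ and $t$, the continuous function $\alpha_a(t)=\arg\det\big(i\Xi'_w(F_a(t))\big)$ is at most $\pi/16$ in absolute value. Let $0\le\chi\le1$ be a cutoff function equal to $1$ near $0$, and put
$$E_a(\zeta)=\exp\Big(\frac1\pi\int\frac{\chi(t)\alpha_a(t)}{t-\zeta}\,dt\Big).$$
Then $|\arg E_a|\le\pi/16$, and $\arg E_a=\alpha_a$ on the real axis near $0$. The functions $E_a^{\pm1}$ form a bounded family in $\A$, and they have bounded $L^4$ means by (A4). The $d\times d$ minors of $\Y_a$ also have bounded $L^4$ means. So we may use (A3) to compute the boundary values of
$$R_a=\frac{i^d\det\Y_{a,w}}{E_a},\qquad Q_a=\frac{i^d\operatorname{adj}(\Y_{a,w})\,\Y_{a,z}}{E_a},$$
where $\operatorname{adj}$ is the adjugate matrix. By Corollary \ref{corcon},
\begin{equation}\label{eqRQ}
\mathrm bR_a=\det\Lambda_a\,\frac{|\det\Xi'_w(F_a)|}{|\mathrm bE_a|},\qquad\mathrm bQ_a=\mathrm bR_a\,S'(F_a).
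\end{equation}
In particular $\mathrm bR_a$ is real. By (A2), the functions $R_a$ are smooth up to the real axis, with uniform bounds.

\vspace{0.3cm}\noindent{\it Step 1: $F_0$ is smooth.}
Any $d\times d$ minor of $\Y_0$, divided by $E_0$, has boundary values equal to $\mathrm bR_0$ times a continuous function. Suppose that $\mathrm bR_0$ vanishes to infinite order at $0$. By Lemma \ref{lemdiv} and (A2), all these minors are then $O(y^k)$ at $\zeta=iy$, for every $k$. This contradicts \eqref{eqYa} and the Cauchy--Binet formula, because $\|DF(\gamma_0(iy))\|\le C/y$ and $\Xi(0)$ has rank $d$.

Thus $\mathrm bR_0$ has a finite order $k\geq0$ at $0$. By Lemma \ref{lemdiv} and (A2), $\zeta^{-k}R_0$ is smooth up to the real axis and nonzero at $0$, so it is invertible in $\A$. By \eqref{eqRQ} and Lemma \ref{lemdiv} again, $Q_0/R_0$ belongs to $\A$ and has boundary values $S'(F_0)$. So the boundary values of $(F_0,Q_0/R_0)$ are continuous and lie in the graph of $S'$, which is totally real by Lemma \ref{lemtr}. By Lemma \ref{lemrefl}, $F_0$ is smooth on the real axis near $0$.

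\vspace{0.3cm}\noindent{\it Step 2: $R_0(0)\ne0$.}
Now $\Xi'_w(F_0(t))^{-1}$ is smooth, and so it is the boundary value of a smooth matrix with entries in $\A$. Multiplying $\Y_{0,w}$ by this matrix, we see that the real matrix $\Lambda_0$ is a boundary value from $\A$. By (A2), $\Lambda_0$ is smooth, and so $\Y_0$ is smooth up to the real axis.

Suppose that $c\Lambda_0(0)=0$ for some $c\in\R^d$. Then $c\,\Y_0(iy)=O(y)$. Since $F$ is continuous on $\widehat{M_1}$, the Cauchy estimates give $\|DF(\gamma_0(iy))\|=o(1/y)$. By \eqref{eqYa} we get $c\,\Xi(0)=0$, that is, $c=0$. Hence $\Lambda_0(0)$ is invertible. As $\alpha_0$ is smooth near $0$, the function $E_0$ is continuous and nonzero there. By \eqref{eqRQ}, $R_0(0)\ne0$.

\vspace{0.3cm}\noindent{\it Step 3: $F$ is smooth.}
As $a\to0$, we have $\alpha_a\to\alpha_0$ uniformly. So $R_a\to R_0$ pointwise in the open half-disc, and then uniformly near $0$, since the $R_a$ are bounded in $\mathcal C^1$. Therefore $|R_a|$ is bounded from below on a fixed half-disc, for all small $a$. The maps $(F_a,Q_a/R_a)$ thus form a bounded family in $\A$, with boundary values in the graph of $S'$. By Lemma \ref{lemrefl}, the maps $t\mapsto F(X(a+tT))$ are uniformly bounded in every $\mathcal C^l$.

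In other words, all the derivatives $\partial_T^l(F\circ X)$ are bounded on a fixed neighborhood of $0$. Apply this to a basis $T_1,\ldots,T_{2n+d}$ of vectors close to $T_0$. The operators $\sum_j\partial_{T_j}^{2l}$ are elliptic, so $F\circ X$ is smooth near $0$.

\vspace{0.3cm}\noindent{\it Step 4: $dF_0$ is invertible.}
Since $F$ is smooth near $0$, we may repeat the construction with a set $M_1$ so small that the approximating polynomials converge to $F$ in $\mathcal C^1(M_1)$. As $M$ is generic, their Jacobian matrices converge uniformly on $M_1$, hence on $\widehat{M_1}$. So $DF$ extends continuously to $0$, where it is the complex linear extension of the differential of $F$. Letting $\zeta\to0$ in \eqref{eqYa}, we get
$$\Lambda_0(0)\,\Xi'(0)\,DF(0)=\Xi(0).$$
Thus the kernel of the differential lies in $T_0^cM$. The real $1$-forms $\omega=i\Xi|_{TM}$ and $\omega'=i\Xi'|_{TM'}$ satisfy $F^*\omega'=B\omega$, where $B$ is a smooth matrix with $B(0)=\Lambda_0(0)^{-1}$. So $F^*d\omega'=B(0)d\omega$ on $T^c_0M$. The kernel of the differential is therefore contained in the kernel of $d\omega|_{T_0^cM}$, which is $\bigcap\ker A_j=\{0\}$.

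\vspace{0.3cm}
For the last assertion we use the theorem of Baouendi, Jacobowitz and Treves \cite{bjt}: a smooth CR diffeomorphism between real-analytic generic submanifolds, which extends holomorphically to a wedge, extends holomorphically to a neighborhood provided that the target is essentially finite. Condition $\bbb$ implies essential finiteness.
\end{proof}

\subsection{Jet determination of CR homeomorphisms}
A map which is only continuous has no jets, but its order of contact with the identity is meaningful.

\begin{cor}\label{corjet}
Let $M\subset\C^N$ be a smooth generic submanifold which is strongly Levi nondegenerate at $0$ and satisfies $\aaa$. There is an integer $k$ such that every germ at $0$ of a CR homeomorphism $F$ of $M$ with
$$F(Z)=Z+o(|Z|^k),\qquad Z\in M,\quad Z\to0,$$
is the identity. One can take $k=2$ if $M$ is strongly pseudoconvex, or if its model quadric admits a nondefective stationary lift in the sense of \cite{bm}.
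\end{cor}
\begin{proof}
By Theorem \ref{theomain}, $F$ is a smooth CR diffeomorphism, and its $k$-jet at $0$ is that of the identity. Kim and Zaitsev \cite{kz} proved that smooth CR diffeomorphisms of a finitely nondegenerate CR manifold of finite type are determined by a finite jet. The $2$-jet suffices in the two cases of the statement, by \cite[Theorem 1.1]{tu20} and \cite[Theorem 0.1]{bm} respectively.
\end{proof}

Tumanov \cite{tu89} showed that CR diffeomorphisms between open pieces of quadrics satisfying $\aaa$ and $\bbb$ are rational. By Theorem \ref{theomain}, the same holds for CR homeomorphisms of strongly Levi nondegenerate quadrics satisfying $\aaa$. This removes the strong pseudoconvexity from Forstneri\v c's theorem \cite{fo2}.

\begin{remark}
An invertible combination of the Levi forms is used in Lemma \ref{lemsign} and in the first point of Lemma \ref{lemtr}. By Theorem \ref{theoinv}, it is enough that it exist on one of the two submanifolds, the other one satisfying $\bbb$. Our proof does not cover the case where both submanifolds satisfy $\bbb$ and neither is strongly Levi nondegenerate. We have not treated submanifolds of finite smoothness.
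\end{remark}

\begin{thebibliography}{99}
\small
\bibitem{ber} M.S. Baouendi, P. Ebenfelt, L.P. Rothschild, {\it Real submanifolds in complex space and their mappings}, Princeton University Press, 1999.
\bibitem{bjt} M.S. Baouendi, H. Jacobowitz, F. Treves, {\it On the analyticity of CR mappings}, Ann. of Math. 122 (1985), 365--400.
\bibitem{bt} M.S. Baouendi, F. Treves, {\it A property of the functions and distributions annihilated by a locally integrable system of complex vector fields}, Ann. of Math. 113 (1981), 387--421.
\bibitem{bch} S. Berhanu, P.D. Cordaro, J. Hounie, {\it An introduction to involutive structures}, Cambridge University Press, 2008.
\bibitem{bbm} F. Bertrand, L. Blanc-Centi, F. Meylan, {\it Stationary discs and finite jet determination for non-degenerate generic real submanifolds}, Adv. Math. 343 (2019), 910--934.
\bibitem{bm} F. Bertrand, F. Meylan, {\it Nondefective lifts of stationary discs and the 2-jet determination problem}, arXiv:2611.26498.
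\bibitem{bp} A. Boggess, J.C. Polking, {\it Holomorphic extension of CR functions}, Duke Math. J. 49 (1982), 757--784.
\bibitem{br} A. Browder, {\it Cohomology of maximal ideal spaces}, Bull. Amer. Math. Soc. 67 (1961), 515--516.
\bibitem{dp} K. Diederich, S. Pinchuk, {\it The inverse of a CR-homeomorphism is CR}, Internat. J. Math. 4 (1993), 379--394.
\bibitem{do} Y. Domar, {\it On the existence of a largest subharmonic minorant of a given function}, Ark. Mat. 3 (1957), 429--440.
\bibitem{fe} C. Fefferman, {\it The Bergman kernel and biholomorphic mappings of pseudoconvex domains}, Invent. Math. 26 (1974), 1--65.
\bibitem{fo1} F. Forstneri\v c, {\it Mappings of strongly pseudoconvex Cauchy--Riemann manifolds}, Proc. Sympos. Pure Math. 52, Part 1 (1991), 59--92.
\bibitem{fo2} F. Forstneri\v c, {\it Mappings of quadric Cauchy--Riemann manifolds}, Math. Ann. 292 (1992), 163--180.
\bibitem{gm} J. Gregorovi\v c, F. Meylan, {\it Construction of counterexamples to the 2-jet determination Chern--Moser theorem in higher codimension}, Math. Res. Lett. 29 (2022); arXiv:2010.10220.
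\bibitem{kz} S.-Y. Kim, D. Zaitsev, {\it Equivalence and embedding problems for CR-structures of any codimension}, Topology 44 (2005), 557--584.
\bibitem{lah} P. Lahond\`es, {\it Extension d'hom\'eomorphismes CR entre vari\'et\'es polyn\^omialement rigides}, Publ. Mat. 46 (2002), 327--352.
\bibitem{la} B. Lamel, {\it A $\mathcal C^\infty$-regularity theorem for nondegenerate CR mappings}, Monatsh. Math. 142 (2004), 315--326.
\bibitem{le} L. Lempert, {\it La m\'etrique de Kobayashi et la repr\'esentation des domaines sur la boule}, Bull. Soc. Math. France 109 (1981), 427--474.
\bibitem{pi} S. Pinchuk, {\it A boundary uniqueness theorem for holomorphic functions of several complex variables}, Mat. Zametki 15 (1974), 205--212.
\bibitem{pk} S. Pinchuk, S. Khasanov, {\it Asymptotically holomorphic functions and their applications}, Mat. Sb. 134 (1987), 546--555.
\bibitem{pt} S. Pinchuk, Sh. Tsyganov, {\it The smoothness of CR-mappings between strictly pseudoconvex hypersurfaces}, Math. USSR-Izv. 35 (1990), 457--467.
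\bibitem{sj} J. Sj\"ostrand, {\it Singularit\'es analytiques microlocales}, Ast\'erisque 95 (1982).
\bibitem{tu88} A. Tumanov, {\it Extension of CR-functions into a wedge from a manifold of finite type}, Mat. Sb. 136 (1988), 128--139.
\bibitem{tu89} A. Tumanov, {\it Finite-dimensionality of the group of CR automorphisms of a standard CR manifold, and proper holomorphic mappings of Siegel domains}, Izv. Akad. Nauk SSSR Ser. Mat. 52 (1988), 651--659.
\bibitem{tu94} A. Tumanov, {\it Analytic discs and the regularity of CR mappings in higher codimension}, Duke Math. J. 76 (1994), 793--807.
\bibitem{tu01} A. Tumanov, {\it Extremal discs and the regularity of CR mappings in higher codimension}, Amer. J. Math. 123 (2001), 445--473.
\bibitem{tu04} A. Tumanov, {\it Addendum to ``Extremal discs and the regularity of CR mappings in higher codimension''}, Amer. J. Math. 126 (2004), 687--692.
\bibitem{tu20} A. Tumanov, {\it Stationary discs and finite jet determination for CR mappings in higher codimension}, Adv. Math. 371 (2020); arXiv:1912.03782.
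\bibitem{we} S.M. Webster, {\it On the reflection principle in several complex variables}, Proc. Amer. Math. Soc. 71 (1978), 26--28.
\bibitem{wer} J. Wermer, {\it On algebras of continuous functions}, Proc. Amer. Math. Soc. 4 (1953), 866--869.
\end{thebibliography}

\end{document}
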